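\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Rem}[theorem]{Remark}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pf}{\noindent{\bf Proof}. }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Countable Markov partitions with a fold and non-uniformly hyperbolic horseshoes of dimension up to $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study systems made of countably many hyperbolic branches and a quadratic fold, and carry out parameter exclusion for them without assuming that the Jacobian is small. As an application we unfold a tangency of a horseshoe which does not expand area and whose stable and unstable dimensions satisfy $2d_s+d_u<2$. For most parameters the maximal invariant set is totally disconnected, contains no attractor, and has Lyapunov exponents bounded away from zero for all ergodic measures. This allows horseshoes of dimension up to $3/2$, and all horseshoes of H\'enon maps with $0<|b|\le 1/2$. The theorem of Palis and Yoccoz is limited to dimension below $6/5$.
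\end{abstract}

\section{Introduction}

\noindent Jakobson and Newhouse \cite{JN} constructed SRB measures for maps of a square with countably many hyperbolic branches. Jakobson and Simonelli \cite{JS} developed thermodynamic formalism for such maps when contraction is stronger than expansion. These models contain no fold. To obtain them from a H\'enon map one has to control returns to the fold by excluding parameters, and the known arguments \cite{BC}, \cite{WY}, \cite{BY}, \cite{Ta} need a Jacobian $b$ of unspecified smallness. In \cite{JS} the authors ask for estimates that survive the induction and could be used at the classical value $b=0.3$.\\

\noindent The main result obtained far from one-dimensional maps is due to Palis and Yoccoz \cite{PY}. They unfold a tangency of a horseshoe with stable and unstable dimensions $d_s,d_u$. If $d_s+d_u<1$, most parameters are uniformly hyperbolic \cite{PT}. If $d_s+d_u>1$, this is generically false \cite{MY}. Palis and Yoccoz proved that most parameters give a non-uniformly hyperbolic horseshoe without attractors, provided that
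\begin{equation}\label{PYcond}(d_s+d_u)^2+\max(d_s,d_u)^2<d_s+d_u+\max(d_s,d_u).
\end{equation}
See also \cite{MPY}. This condition forces $d_s+d_u<6/5$, and it forces $d_s\to0$ as $d_u\to1$. For comparison, the numerical values for the H\'enon attractor are $d_u=1$ and $d_s\approx0.26$. Berger and Yoccoz \cite{BY} single out large dimension as a major obstacle in the subject.\\

\noindent Here we add a fold to models of the type considered in \cite{JN}, \cite{JS}, and find one inequality which can be maintained through the induction. For horseshoes which do not expand area, the resulting condition is $2d_s+d_u<2$. It allows every $d_u<1$ as soon as $d_s\le1/2$, and it holds automatically in the H\'enon family for $|b|\le1/2$. With no assumption on area we need $d_s+d_u+\max(d_s,d_u)<2$, which is also strictly weaker than (\ref{PYcond}).

\begin{Rem}
We do not settle the question in \cite{JS} about SRB measures near $(a,b)=(1.4,0.3)$. We approach, but do not pass, the dimension $3/2$ named in the open problems of \cite{BY}. In \cite{PY} the stable set of the horseshoe is also shown to have zero area. In our larger range we prove this only for area preserving maps.
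\end{Rem}

\noindent The main new idea is to construct no critical points and to continue no orbits in the parameter. Instead we compare two orbits with different parameters through the exact linear equation satisfied by their difference. Several tools are borrowed. Essential returns and the exclusion of large deviations come from \cite{BC}. Our admissible strings are modelled on those of \cite{JS} and on Yoccoz's strong regularity \cite{BY}. Branches are written implicitly as in \cite{PY}. Eliminating the sites of a Jacobi matrix scale by scale is a method from localization theory \cite{FS}. A toy model for the role of dimension in parameter selection was studied in \cite{BM}.

\section{Description of models and statement of results}

\be
\item \textbf{Description of the model.}

A model has ordinary, initial and terminal {\it letters}. An ordinary letter $w$ carries two $C^2$ functions $A_w,B_w$ of $(x,x',a)\in[-1,1]^3$ and two integers $p_w,h_w$. We put $n_w=p_w+h_w$. A terminal letter carries only $A_w$, which is independent of $x'$. An initial letter carries only $B_w$, which is independent of $x$.

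An {\it orbit} with parameter $a$ consists of an interval of integers, called {\it sites}, numbers $x_k\in[-1,1]$, and letters $w_{k-1},w_k$ on the two sides of each site $k$, such that
\begin{equation}\label{orbit}
x_k^2-a-B_{w_{k-1}}(x_{k-1},x_k,a)-A_{w_k}(x_k,x_{k+1},a)=0 .
\end{equation}
Letters between two sites are ordinary. A first site is preceded by an initial letter, and a last site is followed by a terminal one.

Sites represent passages through the fold. An ordinary letter represents a branch which maps a vertical strip of width about $2^{-p_w}$ onto a horizontal strip of height about $2^{-h_w}$. The {\it mirror image} of a statement is obtained by reversing the order of sites and exchanging $(A,x,p,d_u)$ with $(B,x',h,d_s)$. We assume the following conditions and their mirror images.

\item \textbf{Hyperbolicity and distortion conditions.}

For every ordinary letter, with $\alpha=\partial_{x'}A_w$:
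\be
\item[H1.] $p_w\ge N_0$ and $n_w\le K_0p_w$.
\item[H2.] $2^{-p_w+4}\le|\alpha|\le2^{-p_w+\delta n_w}$.
\item[D1.] $|\partial_x\alpha|,\ |\partial_{x'}\alpha|\le|\alpha|$ and $|\partial_a\alpha|\le n_w|\alpha|$.
\ee

\item \textbf{Geometric conditions.}

These concern ordinary and terminal letters. For $w\ne w'$ put $g_{ww'}=A_w(x,x_1,a)-A_{w'}(x,x_2,a)$.
\be
\item[G1.] $|A_w|\le4$ and $|\partial_xA_w|,\ |\partial_aA_w|,\ |\partial_x^2A_w|,\ |\partial_x\partial_aA_w|\le\delta$.
\item[G2.] The first derivatives of $g_{ww'}$ in $x,x_1,x_2$ have modulus at most $|g_{ww'}|$.
\item[G3.] For any $0\le s\le s'$ the letters can be coloured with at most $2^{d_u(s'-s)+\delta(s'+N_0)}$ colours so that, for $w\ne w'$ of the same colour, $|g_{ww'}|$ never lies in $[2^{-s'},2^{3-s}]$.
\ee

\item \textbf{A result about the models.}

Write $p_l,h_l,n_l$ for the integers of $w_l$, and $N(i,j)=N(j,i)=\sum_{i\le l<j}n_l$ for $i\le j$. Let $H$ be the tridiagonal matrix obtained by differentiating the left sides of (\ref{orbit}) in the variables $x_k$.

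\begin{theorem}\label{model}
Fix $K_0$ and $d_s,d_u\in[0,1]$ with $2d_s+d_u<2$. There is $c>0$ such that the following holds for all small $\delta$ and all $N_0$ large in terms of $\delta$. Suppose that a model satisfies the conditions above, and that either $2d_u+d_s<2$ or
\be
\item[H3.] $h_w\ge p_w-\delta n_w$ for all ordinary letters.
\ee
Then for all $a$ outside a set of measure at most $2^{-cN_0}$:
\be
\item[(a)] For any shift invariant probability on two-sided infinite orbits, almost every orbit has the following property and its mirror image. For arbitrarily large $k$, the equation $Hz=0$ at the sites $1,\dots,k-1$ has a solution with $z(k)=1$ and $|z(0)|,|z(1)|\le2^{-cN(1,k)}$.
\item[(b)] For each sequence of letters, the values of $x_0$ on orbits with these letters form a set of measure zero.
\ee
\end{theorem}

\item \textbf{Unfolding of a tangency and statement of the main theorem.}

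Let $f_t$ be a $C^\infty$ family of surface diffeomorphisms. Let $K$ be a horseshoe of $f_0$, that is, an infinite totally disconnected basic set of saddle type. Let $d_s,d_u<1$ be the Hausdorff dimensions of its intersections with local stable and unstable manifolds. Suppose that the unstable manifold of a periodic point of $K$ has a quadratic tangency with the stable manifold of a periodic point of $K$, possibly the same one. Suppose that this tangency unfolds with nonzero speed.

Let $U$ be a small isolating neighbourhood of $K$, made of disjoint closed Markov rectangles whose boundaries miss the orbit of tangency. Let $z_-$ be the last point of this orbit before it first leaves $U$. Let $z_+=f_0^\ell(z_-)$ be the first point from which it stays in $U$.

Choose a coordinate $X$ near $z_+$ which vanishes on the continuation of the stable manifold. We may change the sign of $X$ and reparametrize $t$. The Morse lemma then gives a function $\xi$ near $z_-$ with $X\circ f_t^\ell=t-\xi^2$ on the continuation of the unstable manifold. Put $y=X\circ f_t^\ell-t+\xi^2$ and $Y=\xi\circ f_t^{-\ell}$. Then $(\xi,y)$ and $(X,Y)$ are coordinates, and
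\begin{equation}\label{fold}
f_t^\ell(\xi,y)=(t-\xi^2+y,\ \xi).
\end{equation}
For $|t|\le\eps$ define
\[
V=\{|\xi|\le\sqrt\eps,\ |y|\le\eps\},\qquad W=U\cup\bigcup_{0<j<\ell}f_t^j(V),\qquad \Lambda_{t,\eps}=\bigcap_{n\in\mathbb Z}f_t^n(W).
\]

In \cite{PY} the two periodic orbits are different, and the leaves of $K$ lie in $\{X\ge0\}$ and $\{y\le0\}$. Orbits which stay near $K$ and the orbit of tangency then obey the same inequalities, since they must travel from one periodic orbit to the other near $K$. By (\ref{fold}) they satisfy $\xi^2+X+|y|=t$. So in that setting $\Lambda_{t,\eps}$ is the maximal invariant set in a fixed neighbourhood. We do not need these extra assumptions.

\begin{theorem}\label{main}
{\bf (Non-uniformly hyperbolic horseshoes)} Assume one of the following:
\be
\item[(i)] no periodic orbit in $K$ expands area, and $2d_s+d_u<2$;
\item[(ii)] $d_s+d_u+\max(d_s,d_u)<2$.
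\ee
Then there are $c,\chi>0$ such that for small $\eps$, and for all $t\in[-\eps,\eps]$ outside a set of measure at most $\eps^{1+c}$:
\be
\item[(a)] every ergodic measure of $f_t$ on $\Lambda_{t,\eps}$ has Lyapunov exponents $\lambda^-\le-\chi$ and $\lambda^+\ge\chi$;
\item[(b)] $\Lambda_{t,\eps}$ is totally disconnected.
\ee
\end{theorem}

\begin{Cor}\label{noattr}
For these parameters all periodic points in $\Lambda_{t,\eps}$ are saddles. The set $\Lambda_{t,\eps}$ contains no attractor or repeller and carries no SRB measure. If $f_t$ preserves area, almost every point of $W$ leaves $W$ in both directions of time.
\end{Cor}

\begin{Cor}\label{henon}
Condition (i) holds for every horseshoe of every H\'enon map $(x,y)\mapsto(1-ax^2+y,bx)$ with $0<|b|\le1/2$.
\end{Cor}

For area preserving maps, (i) allows $\dim K<4/3$, while (\ref{PYcond}) allows $\dim K<6/5$.
\ee

\section{Admissible strings and depths of returns}

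In this section and the next we prove Theorem \ref{model}. Fix $0<D<1/2$ with
\begin{equation}\label{D}
d_s+(1-D)d_u<1 .
\end{equation}
If H3 is not assumed, we also require the mirror inequality. Put $\gamma=(1-2D)^2/(8K_0)$ and $\eta=10^{-3}$. Constants $C$ depend only on $K_0,d_s,d_u$. The symbol $\nu$ denotes any quantity which can be made arbitrarily small by taking $\delta$ small and then $N_0$ large. We write $q\wedge Q=\min(q,Q)$.

\be
\item \textbf{Admissible strings.}

Fix a sequence of letters and a string of integers $q_k\ge0$, called {\it depths}. For $i<j$ put
\[
S(i,j)=\sum_{i\le l<j}p_l-\sum_{i<l<j}q_l,\qquad T(i,j)=S(i,j)-q_j,\qquad T(i,i)=0.
\]
Define $S^-$ like $S$, with $h_l$ in place of $p_l$.

Take a base site $i$. For $k>i$ let $I^i_k=[S(i,k),\,S(i,k)+q_k]$. Let $R^i_k$ be the largest right endpoint of $I^i_{i+1},\dots,I^i_k$, and let $R^i_i=0$. The points of the disjoint sets $I^i_k\cap(R^i_{k-1},\infty)$ are called {\it essential}. Let $E^i(r)$ be the measure of the essential points in $[0,r]$. The string is {\it right admissible} if
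\be
\item[A1.] $E^i(r)\le Dr$ for every site $i$ and all $0\le r\le2q_i$.
\ee
It is {\it admissible} if it satisfies A1 and, when H3 is not assumed, the mirror image of A1.

We use two observations. First, A1 is preserved if we cut the string at a site and lower the depth of that last site. Second, for $i<j<k$ we have $I^i_k=T(i,j)+I^j_k$. Under this translation the right endpoint of $I^i_j$ corresponds to $2q_j$.

\begin{Prop}\label{comb}
For a right admissible string and $i<k$:
\be
\item[(a)] $q_k\le E^i(R^i_k)$;
\item[(b)] $\sum_{i<l\le k}q_l\le R^i_k/(1-2D)$;
\item[(c)] if $q_l\le q_i$ for $i<l\le k$, then $T(i,k)\ge2\gamma N(i,k)$.
\ee
\end{Prop}

\Pf (a) We use induction on $k-i$. Let $\sigma$ be the length of the part of $I^i_k$ below $R^i_{k-1}$. The rest of $I^i_k$ is essential, so it suffices to show $\sigma\le E^i(R^i_{k-1})$. If $\sigma>0$, choose $j\in(i,k)$ such that $I^i_j$ ends at $R^i_{k-1}$. Cut the string at $k$ and lower $q_k$ to $\sigma$. The new string has $R^j_k\le2q_j$. By induction and A1,
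\[
\sigma\le E^j(2q_j)\le q_j\le E^i(R^i_{k-1}).
\]

(b) Consider a point of $I^i_l$ below $R^i_{l-1}$. Let $j\in(i,l)$ be the last site for which $I^i_j$ ends at or above this point. With base $j$ the point becomes a point of $I^j_l\cap(R^j_{l-1},2q_j]$. For fixed $j$ these sets are disjoint and have total measure at most $2Dq_j$. Hence $\sum q_l\le R^i_k+2D\sum q_l$.

(c) We use induction on $k-i$. Put $R=R^i_k$ and choose $j\in(i,k]$ such that $I^i_j$ ends at $R$. Then $R^j_k\le2q_j$. By (a) and A1, the depths in $(j,k]$ are at most $q_j$. So $T(j,k)\ge0$, and $T(i,k)\ge T(i,j)=R-2q_j$.

If $R\le2q_i$, then $q_j\le DR$ by (a). Otherwise
\[
q_j\le E^i(R)\le R-2(1-D)q_i\le R-2(1-D)q_j .
\]
In both cases $q_j\le R/(3-2D)$, and so $T(i,k)\ge(1-2D)R/3$. By (b),
\[
\sum_{i\le l<k}p_l=T(i,k)+\sum_{i<l\le k}q_l\le\frac{4\,T(i,k)}{(1-2D)^2}.
\]
Now apply H1. \qed

We call a string {\it sparse} if
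\begin{equation}\label{sparse}
S(i,j),\ S^-(i,j)\ \ge\ y+\gamma N(i,j)
\end{equation}
whenever $i<j$, $y$ is an integer with $0\le y\le\min(q_i,q_j)$, and all depths in $(i,j)$ are less than $y$. {\it Admissible strings are sparse.} For $S$, lower $q_j$ to $y$ and apply (c). For $S^-$, use the mirror image or H3.

For a sparse string bounded by $Q$ we have
\begin{equation}\label{growth}
T(i,k)\ge\gamma N(i,k)\ \text{ if }q_i=\max_{[i,k]}q,\qquad S(i,k)\ge\gamma N(i,k)-Q\ \text{ for all }i<k.
\end{equation}
For the first inequality, apply (\ref{sparse}) to $i$ and the first deepest site $j$ of $(i,k]$, and repeat from $j$. The same argument works leftwards. The second inequality follows by applying it on both sides of a deepest site of $(i,k)$.

\begin{Lem}\label{first}
Suppose that $q\wedge Q$ is right admissible and $q\wedge(Q+1)$ is not. Then $2Q+2\ge N_0$, and the string $q\wedge Q$ has a site $i$ of depth $Q$ with $E^i(2Q)\ge2DQ-2$.
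\end{Lem}

\Pf Let A1 fail for $q\wedge(Q+1)$ at $(i,r)$. Then $N_0\le p_i\le r\le2Q+2$. We claim that the functions $E^i$ of the two strings agree on $[0,2(q_i\wedge Q)]$. Let $k>i$ be the first site with $q_k>Q$. If there is none, the claim is clear. The two functions agree up to $R^i_k$, computed for $q\wedge Q$. If $R^i_k\le2(q_i\wedge Q)$, then $Q>0$, and Proposition \ref{comb}(a) gives $Q\le2DQ$, which is false. This proves the claim. Hence $r>2(q_i\wedge Q)$, so $q_i>Q$ and $E^i(2Q)\ge Dr-2$. \qed

\item \textbf{Elimination of sites.}

Put $\kappa(i,j)=2^{-\gamma N(i,j)/4}$. Then
\begin{equation}\label{kappa}
\kappa(i,j)\kappa(j,k)\le\kappa(i,k),\qquad\sum_{j\ne i}\kappa(i,j)\le\nu .
\end{equation}
In this item $H$ is any tridiagonal matrix on an interval of sites, with $|H(k,k)|\le3$, whose entries $H(k,k+1)$ and $H(k+1,k)$ obey the bounds in H2 and in its mirror image.

Given a string $q$ and an integer $y\ge0$, the sites with $q_k\ge y$ are the {\it anchors} at level $y$. The components of their complement are the {\it blocks}. Suppose that the restriction of $H$ to the blocks has a bounded inverse $\Gamma$. For an anchor $k$ let $z_k$ be the column and $\varphi_k$ the row, constructed with $\Gamma$, such that:
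\begin{itemize}
\item both equal $1$ at $k$ and vanish at the other anchors;
\item $Hz_k$ and $\varphi_kH$ vanish on the blocks.
\end{itemize}
They are supported on $k$ and the adjacent blocks. The Schur complement $H^y(i,j)=\varphi_iHz_j$ is tridiagonal on the set of anchors. Put $\Theta^y_k=H^y(k,k)$. At level $0$ we have $H^0=H$.

\begin{Prop}\label{elim}
Suppose that for each $y'<y$ the string $q\wedge y'$ is sparse and $1/3\le2^{y'}|\Theta^{y'}_k|\le3$ at the sites of depth $y'$. Then the objects above exist at level $y$, and:
\be
\item[(a)] $\|\Gamma\|_{\ell^\infty\to\ell^\infty}\le C2^y$, and $|z_k(l)|,|\varphi_k(l)|\le\kappa(k,l)$;
\item[(b)] if $k$ is the last anchor and $e$ is the last site, then
\[
2^{-T(k,e)}\le|\varphi_k(e)|\le2^{-T(k,e)+2\delta N(k,e)};
\]
\item[(c)] if $q\wedge y$ is sparse, then $|H^y(i,j)|\le2^{-y}\kappa(i,j)^3$ for $i\ne j$;
\item[(d)] if $y\ge1$, then $|\Theta^y_k-\Theta^{y-1}_k|\le\nu2^{-y}$ at every anchor.
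\ee
\end{Prop}

\Pf We use induction on $y$. We also prove that the determinant of a block with $m$ sites has modulus within a factor $4^m$ of $\prod2^{-q_l}$. This implies (b) and (c). Indeed, by Cramer's rule $|\varphi_k(e)|$ and $|H^y(i,j)|$ are products of consecutive off-diagonal entries divided by such a determinant, and we apply H2 and (\ref{sparse}).

To pass from $y$ to $y+1$, let $M$ be the restriction of $H^y$ to the sites of depth $y$. By (c), its off-diagonal entries are at most $3\kappa^3$ times its diagonal ones. The Neumann series and (\ref{kappa}) give
\begin{equation}\label{Minv}
|M^{-1}(i,j)|\le4\cdot2^y\kappa(i,j)^2 .
\end{equation}
On a finite run of such sites, $\det M$ is the product of the diagonal entries up to a factor $1\pm\nu$ per site. Determinants multiply under Schur complementation, so the claim about determinants persists. Statement (d) follows from (c) and (\ref{Minv}).

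The new inverse is $\Gamma+\sum_{i,j}z_iM^{-1}(i,j)\varphi_j$. The added term has norm at most $5\cdot2^y$, and these bounds sum geometrically.

By (c) and (\ref{Minv}), the new column $z_k^{\rm new}$ satisfies $|z_k^{\rm new}(j)|\le\kappa(k,j)^2$ at sites $j$ of depth $y$. Moreover $z_k^{\rm new}=z_k+\sum_jz_k^{\rm new}(j)z_j$. Iterating this formula bounds $|z_k^{\rm new}(l)|$ by the sum of $\prod\kappa(k_{m-1},k_m)^2$ over all chains from $k$ to $l$ with strictly decreasing depths. By (\ref{kappa}) this sum is at most $\kappa(k,l)$. Rows are treated in the same way. \qed

\item \textbf{Depths along an orbit.}

Let $H$ be the matrix of an orbit. We define its depths inductively. All sites are anchors at level $0$. Suppose that $q\wedge y$ has been defined, and that $q\wedge y'$ is admissible for all $y'\le y$. We then call the orbit {\it $y$-regular}. An anchor with $|\Theta^y_k|>2^{-y-1}$ receives depth $y$. The remaining anchors are the anchors at level $y+1$. This defines $q\wedge(y+1)$.

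By G1 and Proposition \ref{elim}(d), $|\Theta^y_k|\le(2+\nu)2^{-y}$ at every anchor. So Proposition \ref{elim} applies at each step. Every orbit is $0$-regular.
\ee

\section{Comparison of orbits and parameter exclusion}

\be
\item \textbf{The difference of two orbits.}

Consider two $Q$-regular orbits. Objects of the second are marked by primes. Here and in the next two items $q$ stands for $q\wedge Q$, and $\theta_k=\Theta_k^{q_k}$. Let $J=[e_-,e_+]$ be a finite interval of sites. Assume that the letters between the sites of $J$ are the same for both orbits, and that
\begin{equation}\label{alike}
q_k=q_k',\qquad|\theta_k-\theta_k'|\le\eta2^{-q_k}\qquad(k\in J).
\end{equation}

Put $\hat S=S-3\delta N$, with $\hat S(k,e+1)=\infty$ if $w_e$ is terminal. We assume that the right end $e=e_+$ is of one of two kinds:
\begin{itemize}
\item {\it splitting}: $w_e\ne w_e'$;
\item {\it remote}: $w_e=w_e'$ and $\hat S(k,e+1)\ge q_k$ for all $k\in J$.
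\end{itemize}
We assume the mirror statement at the left end.

Put $u_k=x_k'-x_k$ and $\Delta=a'-a$. With $e=e_+$ let
\[
g_+=A_{w_e'}(x_e',x_{e+1}',a')-A_{w_e}(x_e',x_{e+1},a'),
\]
and let $g_-$ be its mirror image. Subtracting the two equations (\ref{orbit}) gives, on $J$,
\begin{equation}\label{diff}
(\tilde Hu)_k=\beta_k\Delta+g_+1_{k=e_+}+g_-1_{k=e_-},\qquad|\beta_k-1|\le2\delta .
\end{equation}
Here $\tilde H$ is the derivative matrix on $J$, averaged along the segment joining the two orbits. In this average the outer letters and outer variables are those of the first orbit.

Put
\[
\mathcal E_l=|u_l|+|\Delta|+|\tilde H(l,l+1)u_{l+1}|+|\tilde H(l,l-1)u_{l-1}|,
\]
where $\tilde H$ is extended by zero. By G1 and D1, for $l,l+1\in J$,
\begin{equation}\label{offdiag}
|(H-\tilde H)(l,l+1)|\le|\tilde H(l,l+1)|\,(|u_l|+|u_{l+1}|+n_l|\Delta|),
\end{equation}
and likewise for the entry $(l+1,l)$. For $l\in J$,
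\begin{equation}\label{diag}
|(H-\tilde H)(l,l)+u_l|\le2\delta(|u_l|+|\Delta|)+\sum_\pm|\tilde H(l,l\pm1)u_{l\pm1}| .
\end{equation}
In particular these entries of row $l$ are $O(\mathcal E_l)$. The same bounds hold for $H'$, with the sign of $u_l$ reversed.

There are additional {\it end terms}. At the right end they are the entries $H(e,e+1)$ and $H'(e,e+1)$, and the contribution to $H'(e,e)$ of the derivative of $g_+$ in $x_e'$. Let $\tau_+$ be the largest of their moduli. By H2, D1, G1 and G2,
\begin{equation}\label{ends}
\begin{array}{ll}
\tau_+\le\min(2\delta,\,2|g_+|^{3/4})&\text{at a splitting end},\\[2pt]
\tau_+,\ |g_+|\le2^{1-p_e+\delta n_e}&\text{at a remote end}.
\end{array}
\end{equation}
For the first line note that an ordinary end letter has $2^{-p}\le|g_+|$ and $|\alpha|\le2^{-3p/4}$. In the second line both quantities vanish if $w_e$ is terminal.

\begin{Prop}\label{key}
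\be
\item[(a)] Suppose that $0\in J$ and $q_0=Q$. Then $|\Delta|\le C4^{-Q}$, or the two inequalities
\begin{equation}\label{alt}
|\Delta|\le C2^{-T(0,e)+2\delta N(0,e)}|g_+|,\qquad|g_+|\le2^{3+T(0,e)-R^0_e}
\end{equation}
hold with $e=e_+$, or their mirror images hold.
\item[(b)] Suppose that $\Delta=0$ and both ends are remote. Then $|u_j|\le C\sigma_j$ on $J$, where
\[
\sigma_j=2^{-Q}+\kappa(j,e_++1)^{1/2}+\kappa(j,e_--1)^{1/2}
\]
and $\kappa$ is zero across an initial or terminal letter.
\ee
\end{Prop}

\Pf We apply Proposition \ref{elim} to $\tilde H$, level by level, with the string $q$. At level $y$ put $\rho=2^{-y}$. Let $k_-,k_+$ be the first and last anchors in $J$, and put
\[
\Phi_\pm=|\tilde\varphi_{k_\pm}(e_\pm)\,g_\pm| .
\]
Say that a level $y\le Q$ is {\it reached} if $J$ contains an anchor, $\tilde H$ satisfies the hypothesis of Proposition \ref{elim}, and
\begin{equation}\label{reached}
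|\Delta|\le2\rho^2,\qquad\Phi_\pm\le12\rho^2 .
\end{equation}
Level $0$ is reached. Fix a reached level, and let $u_*$ be the maximum of $|u_k|$ over the anchors in $J$.

\medskip
{\it Step 1. The difference on the blocks.} Write $u=u^\circ+u^++u^-$, where $u^\pm=\tilde\Gamma(\cdot,e_\pm)g_\pm$ if $e_\pm$ is not an anchor, and $u^\pm=0$ otherwise. By (\ref{diff}) and Proposition \ref{elim}(a),
\[
|u^\circ|\le C(u_*+2^y|\Delta|)\le C(u_*+\rho).
\]
The function $u^+$ is supported in $(k,e]$, where $k=k_+$ and $e=e_+$. On this block $\tilde\varphi_k(l)=-\tilde H(k,k+1)\tilde\Gamma(k+1,l)$. By Cramer's rule, for $j\le l$ the entry $\tilde\Gamma(j,l)$ is a function of $j$ times a function of $l$. Therefore
\[
|\tilde\varphi_k(l)\,u_j^+|=\Phi_+|\tilde\Gamma(j,l)|\le C\rho\qquad(k<j\le l\le e).
\]
For $k<l<e$, equation (\ref{diff}) bounds $|\tilde H(l,l+1)u_{l+1}|$ by $C(|u_l|+|u_{l-1}|+|\Delta|)$. The first block is symmetric. So for every anchor $k$ and every $l\ne k$,
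\begin{equation}\label{weighted}
|\tilde\varphi_k(l)|\,\mathcal E_l\le C(u_*+\rho).
\end{equation}

At the anchor itself, $|\tilde H(k,k+1)u^+_{k+1}|\le\Phi_+\le12\rho^2$. Also $|\tilde H(k,k+1)|\le\nu$ and $|u_{k+1}|\le2$. Since $\min(12\rho^2,2\nu)\le5\sqrt\nu\,\rho$, we obtain
\begin{equation}\label{near}
|\tilde H(k,k\pm1)u_{k\pm1}|\le\nu(u_*+\rho).
\end{equation}

Finally
\begin{equation}\label{tail}
|\tilde\varphi_{k_\pm}(e_\pm)|\,\tau_\pm\le\nu\rho .
\end{equation}
Indeed, at a splitting right end (\ref{ends}) bounds the left side by $\min(2\delta,2\Phi_+^{3/4})\le C\delta^{1/3}\rho$. At a remote one, Proposition \ref{elim}(b) bounds it by $2^{1-\hat S(k_+,e+1)-\delta N_0}\le\nu2^{-y}$.

\medskip
{\it Step 2. The difference at the anchors.} Let $k\in J$ be an anchor, and let $z_k$ be its column for the full matrix $H$ of the first orbit. Then $\tilde\varphi_kHz_k=\Theta^y_k$ and $\tilde\varphi_k\tilde Hz_k=\tilde\Theta^y_k$. Thus
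\[
\Theta^y_k-\tilde\Theta^y_k=\sum_{l,m}\tilde\varphi_k(l)\,(H-\tilde H)(l,m)\,z_k(m).
\]
The end terms are bounded by (\ref{tail}). The other terms with $m\ne k$ sum to at most $\nu(u_*+\rho)$, by (\ref{weighted}) and $|z_k(m)|\le\kappa(k,m)$. The terms with $m=k$, $l=k\pm1$ obey the same bound, by (\ref{offdiag}) and (\ref{weighted}). The term $l=m=k$ is given by (\ref{diag}) and (\ref{near}). The same argument applies to $H'$. Hence
\[
|\Theta^y_k-\tilde\Theta^y_k+u_k|,\quad|\Theta'^{\,y}_k-\tilde\Theta^y_k-u_k|\ \le\ \nu(u_*+\rho).
\]
By (\ref{alike}) and Proposition \ref{elim}(d), $|\Theta^y_k-\Theta'^{\,y}_k|\le(\eta+\nu)\rho$. Subtracting and maximizing over $k$, we get
\begin{equation}\label{pin}
u_*\le\eta\rho,\qquad|\tilde\Theta^y_k-\Theta^y_k|\le2\eta\rho .
\end{equation}
So if $y<Q$, then $\tilde H$ satisfies the hypothesis of Proposition \ref{elim} at level $y+1$.

\medskip
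{\it Step 3. Passing to the next level.} Multiply (\ref{diff}) by the row $\tilde\varphi_k$. The left side becomes $\sum_j\tilde H^y(k,j)u_j$, whose modulus is at most $4\eta\rho^2$ by (\ref{pin}). Thus for each anchor $k$ there is $\bar\beta_k$ with $|\bar\beta_k-1|\le\nu$ and
\begin{equation}\label{balance}
\Big|\bar\beta_k\Delta+\sum_\pm1_{k=k_\pm}\,\tilde\varphi_k(e_\pm)g_\pm\Big|\le\rho^2/100 .
\end{equation}
If $k_-\ne k_+$, this gives $\Phi_\pm\le3\rho^2$.

The numbers $\Phi_\pm$ do not increase with the level. Indeed, at $e_+$ the new last row equals the old last row multiplied by the value of the new row at $k_+$, and this value has modulus at most $1$. So level $y+1$ is reached unless one of the following occurs:
\be
\item[(1)] $y=Q$;
\item[(2)] $|\Delta|>\rho^2/2$;
\item[(3)] $k_-=k_+$ and $\max\Phi_\pm>3\rho^2$;
\item[(4)] $y<Q$ and $J$ has no anchor at level $y+1$.
\ee

\medskip
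{\it Step 4. Proof of (a).} Consider the last level reached. Case (4) is impossible. In case (2) we use (\ref{balance}) at $k=0$, and in cases (1) and (3) we use (\ref{reached}). In all cases
\[
|\Delta|\le C\big(4^{-Q}+\Phi_+1_{k_+=0}+\Phi_-1_{k_-=0}\big).
\]
Suppose that the middle term is the largest. Then $k_+=0$, and Proposition \ref{elim}(b) gives the first inequality in (\ref{alt}).

If $e=0$, the second inequality follows from G1. Otherwise choose $k\in(0,e]$ such that $I^0_k$ ends at $R^0_e$. All sites of $(k,e]$ have depth less than $q_k$. For if $j$ were the first exception, (\ref{sparse}) would give $S(k,j)+q_j>2q_k$, and $I^0_j$ would end above $R^0_e$. So at level $q_k$, which was reached, $k$ is the last anchor and is not the first. By Step 3 and Proposition \ref{elim}(b),
\[
|g_+|\le3\cdot2^{-2q_k+T(k,e)}=3\cdot2^{T(0,e)-R^0_e}.
\]

\medskip
{\it Step 5. Proof of (b).} At every level reached, $\Phi_\pm^{1/2}\le\sigma_{k_\pm}$ by (\ref{ends}) and Proposition \ref{elim}(a). In cases (1) and (3), (\ref{pin}) gives $|u_k|\le\sigma_k$ at the anchors of the last level.

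Every other site $j$ has a depth $y<Q$ which was reached. We solve the equations obtained in Step 3 for the sites of depth $y$. Using (\ref{Minv}) and $2^y\Phi_\pm\le4\Phi_\pm^{1/2}$, we get
\[
|u_j|\le C\sigma_j+\sum_{k\ne j}\kappa(j,k)^2|u_k| .
\]
So this inequality holds for all $j\in J$. Since $\kappa(j,k)\sigma_k\le\sigma_j$, the claim follows from (\ref{kappa}) by maximizing $|u_j|/\sigma_j$. \qed

\item \textbf{Windows and types.}

Take a $Q$-regular orbit with a site $0$, where $2Q+2\ge N_0$. Let $m_+$ be the first $m\ge0$ with $\hat S(0,m+1)\ge3Q$. Define $m_-$ by the mirror rule. By (\ref{growth}) these sites exist, and
\[
N(m_-,m_+)\le CQ,\qquad\sum_{m_-\le k\le m_+}q_k\le CQ .
\]
Moreover $\hat S(k,m_++1)\ge q_k$ for all $k\le m_+$. For $k>0$ this follows from $\hat S(0,k)<3Q$. For $k=0$ it is clear. For $k<0$ it follows from $\hat S(k,0)\ge-Q$.

The {\it type} of the orbit consists of $m_\pm$, the numbers $p_l,h_l$ for $m_-\le l<m_+$, and the numbers $q_k$ and $\lfloor2^{q_k}\theta_k/\eta\rfloor$ for $m_-\le k\le m_+$. The window has at most $CQ/N_0$ sites. The numbers $p,h,q$ have sum at most $CQ$, and the remaining integers are bounded. Hence there are at most $2^{\delta Q}$ types when $N_0$ is large.

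Given two orbits of the same type, move from $0$ to the right until the next letters differ or $m_+$ is reached. Do the same to the left. This gives an interval $J$ to which Proposition \ref{key} applies.

\item \textbf{Estimates of measure.}

\begin{Prop}\label{exclusion}
There is $c>0$ such that the parameters having an orbit which is $Q$-regular but not $(Q+1)$-regular are covered by intervals of total length at most $2^{-cQ}$. There are no such parameters if $2Q+2<N_0$.
\end{Prop}

\Pf Put $r=2Q$. By Lemma \ref{first} and symmetry, it suffices to consider $Q$-regular orbits with $q_0=Q$ and $E^0(r)\ge Dr-2$. Fix a type. For $0\le l\le m_+$ put
\[
s_l=R^0_l-T(0,l)\ge0,\qquad s_l'=\min\big(p_l,\ r-T(0,l)\big),
\]
with $p_l=\infty$ for a terminal letter. These numbers depend only on the type, because for $l=m_+$ the minimum is $r-T(0,l)$. Whenever $s_l<s_l'$, record the colour of $w_l$ in the colouring G3 for $(s_l,s_l')$.

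We have $s_l'-s_l=\min(S(0,l+1),r)-R^0_l$. The intervals $(R^0_l,S(0,l+1))$ are disjoint and contain no essential points. So the positive differences $s_l'-s_l$ sum to at most $r-E^0(r)$. The error terms $\delta(s_l'+N_0)$ sum to at most $C\delta r$. Hence there are at most $2^{d_u(1-D)r+C\delta r}$ records.

Make the mirror record on the left. There we use only that the essential points have nonnegative measure, and get at most $2^{d_sr+C\delta r}$ records.

We claim that two orbits with the same type and records satisfy
\begin{equation}\label{diam}
|\Delta|\le2^{-r+C\delta r}.
\end{equation}
By Proposition \ref{key}(a) and symmetry we may assume (\ref{alt}). If the right end is remote, then $e=m_+$, and (\ref{ends}) gives $|\Delta|\le C2^{-\hat S(0,e+1)}\le C2^{-3Q}$.

Suppose that it is splitting. By (\ref{alt}), $|g_+|\le2^{3-s_e}$. This implies $|g_+|\le2^{3-s_e'}$. If $s_e\ge s_e'$ that is immediate, and otherwise it holds because the colours agree. On the other hand $|g_+|\ge2^{4-p_e}$ by G2 and H2. Therefore $s_e'=r-T(0,e)$, and the first inequality in (\ref{alt}) gives (\ref{diam}).

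Summing over types and records, the total length is at most
\[
2^{(d_s+(1-D)d_u-1)r+C\delta r}.
\]
By (\ref{D}) this proves the Proposition for small $\delta$. \qed

\item \textbf{Proof of Theorem \ref{model}.}

Remove the intervals of Proposition \ref{exclusion} for all $Q$. Their total length is at most $2^{-cN_0}$, with a smaller $c$. For the remaining parameters every orbit is $Q$-regular for all $Q$. So its depths $q_k\in\{0,1,\dots,\infty\}$ are defined.

(a) By (\ref{sparse}), two anchors $i,j$ at level $y$ satisfy $N(i,j)\ge y$. So at most one depth is infinite. By Poincar\'e recurrence, for almost every orbit all depths are finite, and each value which occurs recurs infinitely often. Hence there are arbitrarily large $k$ with $q_k=\max_{[0,k]}q$.

For such a $k$ put $y=q_k+1$ and raise the depth of $k$ to $y$. The hypothesis of Proposition \ref{elim} at level $y$ still holds. There is no anchor in $[0,k)$, so $z_k$ is the required solution. The mirror statement has the same proof.

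(b) Two orbits with the same parameter, letters and type have two remote ends. We have $N(0,m_++1)\ge3Q$ unless $w_{m_+}$ is terminal, and similarly on the left. So Proposition \ref{key}(b) gives $|u_0|\le C2^{-3\gamma Q/8}$. There are at most $2^{\delta Q}$ types. Letting $Q\to\infty$ finishes the proof. \qed
\ee

\section{Reduction of Theorem \ref{main} to the result for models}

Constants now depend on the family $f_t$, but not on $\eps$.

\be
\item \textbf{Standard estimates.}

Let $v$ be a word of length $m$ for the Markov partition of $K$. On its strip, the corresponding iterate of $f_t$ has the implicit form $X=\mathsf A_v(Y,\xi,t)$, $y=\mathsf B_v(Y,\xi,t)$. Here $(X,Y)$ and $(\xi,y)$ are the unstable and stable coordinates of the first and last points. For long words which start near $z_+$ or end near $z_-$, the inclination lemma allows us to use the coordinates of (\ref{fold}).

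Let $\omega_t(v)=\sup|\partial_\xi\mathsf A_v|$. We use the following facts from uniformly hyperbolic theory and their mirror images, see \cite[Chapter 4]{PT} and \cite[Section 3]{PY}.
\be
\item[S1.] $C^{-1}e^{-Cm}\le\omega_t(v)\le Ce^{-m/C}$. Up to a bounded factor, $\omega_t$ is multiplicative under concatenation. The ratio $|\partial_Y\mathsf B_v/\partial_\xi\mathsf A_v|$ is the Jacobian of the iterate.
\item[S2.] The coordinates of the intermediate iterates have bounded $C^2$ norm in $(Y,\xi,t)$. The derivatives of $\log|\partial_\xi\mathsf A_v|$ of orders one and two are $O(m)$, and its first derivatives in $Y$ and $\xi$ are bounded.
\item[S3.] The number of words with $\omega_0\ge\rho$ is at most $C\rho^{-d_u}$.
\ee

\item \textbf{Construction of the model.}

The ordinary letters are the words followed in $U$, for some $|t|\le\eps$, by an orbit going from $f_t^\ell(V)$ to $V$. The terminal letters are the itineraries of points of $f_t^\ell(V)$ which stay in $U$ forever. Initial letters are defined symmetrically. Put
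\[
A_w(x,x',a)=-\eps^{-1}\mathsf A_w(\sqrt\eps\,x,\sqrt\eps\,x',\eps a),\qquad
B_w(x,x',a)=\eps^{-1}\mathsf B_w(\sqrt\eps\,x,\sqrt\eps\,x',\eps a).
\]
By (\ref{fold}), the values of $\xi/\sqrt\eps$ at the successive visits to $V$ of an orbit in $\Lambda_{t,\eps}$ satisfy (\ref{orbit}) with $a=t/\eps$. Let $N_0=\lfloor\frac14\log_2(1/\eps)\rfloor$. We check the conditions for any given $\delta$ and all small $\eps$.

Let $w\ne w'$ have longest common prefix $v$, of length $m$. Take points with these itineraries and the same coordinate $Y$. At the end of $v$ they lie on one curve tangent to the unstable cones. Their distance is bounded below, since next they enter different rectangles, or one stays in $U$ and the other comes close to $f_0(z_-)\notin U$. So $\mathsf g=\mathsf A_w-\mathsf A_{w'}$ is the integral of $\partial_\xi\mathsf A_v$ over an interval of definite length. By S2,
\begin{equation}\label{prefix}
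C^{-1}\omega_t(v)\le|\mathsf g|\le C\omega_t(v),\qquad|\partial_Y\mathsf g|\le C\omega_t(v),
\end{equation}
and the derivatives of $\mathsf g$ in $(Y,t)$ of order at most two are $O(m^2\omega_t(v))$. After rescaling, the derivatives in G2 are $O(\sqrt\eps\,|g_{ww'}|)$. So G2 holds.

Now take for $w'$ the itinerary of $z_+$, for which $\mathsf A_{w'}=0$. Since $|X|\le3\eps$ on $f_t^\ell(V)$, the word $v$ has a prefix of length comparable to $N_0$ with $\omega_t\le C\eps$ for one value of $t$. By S2 this bound holds for all $|t|\le\eps$. Hence the derivatives in G1 tend to zero with $\eps$. Since $|A_w|\le3$ at some point, G1 follows.

For an ordinary letter we also get $\omega_t(w)\le C\eps$, and $|\alpha|$ is comparable to $\omega_t(w)/\sqrt\eps$. Let $p_w$ be the least integer for which the lower bound in H2 holds. By S1 it is comparable to the length of $w$, and so is $h_w$. Thus H1 holds with $K_0$ independent of $\eps$. Conditions H2 and D1 follow from S2.

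In case (i) the Jacobian along a word of length $m$ is at most $Ce^{C\eps m}$. To see this, complete the word to a periodic one and use S2. This gives H3. In case (ii) both $2d_s+d_u<2$ and $2d_u+d_s<2$ hold.

It remains to check G3. Append an end symbol to each finite word and put $\zeta=\delta(s'+N_0)/4$. Mark in $w$ the first prefix with $\omega_0\le\eps2^{-s+\zeta}$ and the first prefix with $\omega_0\le\eps2^{-s'-\zeta}$. If such a prefix does not exist, mark the end of the word. The colour of $w$ is its part between the two marks. By S1 and S3 there are at most $C2^{d_u(s'-s+2\zeta)}$ colours.

Suppose that $|g_{ww'}|\in[2^{-s'},2^{3-s}]$ at some point. By (\ref{prefix}) the common prefix $v$ has length $O(s'+N_0)$. So $\omega_0(v)$ is within a factor $2^{\zeta/2}$ of $\eps|g_{ww'}|$. Hence the two words have the same first mark, and they differ before their second marks. Their colours are therefore different.

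\item \textbf{Proof of Theorem \ref{main}.}

Let $a=t/\eps$ lie outside the exceptional set of Theorem \ref{model}. This removes a set of parameters $t$ of measure at most $\eps^{1+c}$.

(a) An ergodic measure which gives $V$ zero mass is supported on the continuation of $K$, which is uniformly hyperbolic. Otherwise it induces a shift invariant probability on the orbits of the model. A solution of $Hz=0$ describes a tangent vector along the orbit, with $d\xi=\sqrt\eps\,z(l)$ at the $l$-th visit to $V$. At the first visit this vector is determined by $z(0)$ and $z(1)$. The number $N(1,k)$ is comparable to the time between the visits $1$ and $k$, uniformly in $\eps$. So Theorem \ref{model}(a) gives $\lambda^+\ge\chi$, and its mirror image gives $\lambda^-\le-\chi$.

(b) The set $\Lambda_{t,\eps}\cap V$ is open and closed in $\Lambda_{t,\eps}$. Indeed, a point near $z_-$ is mapped outside $U$, so it can stay in $W$ only through $f_t(V)$. The rectangles are disjoint. Hence all points of a connected subset of $\Lambda_{t,\eps}$ visit $V$ at the same times and have the same letters.

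If there is no visit, the subset lies in the continuation of $K$ and is a point. Otherwise each $x_k$ takes on it a connected set of values, which has measure zero by Theorem \ref{model}(b). So each $x_k$ is constant, and again the subset is a point. \qed

\item \textbf{Proofs of the Corollaries.}

Periodic points are saddles by Theorem \ref{main}(a). An attractor in $\Lambda_{t,\eps}$ would carry an ergodic measure and contain the Pesin unstable curves of this measure. This contradicts Theorem \ref{main}(b). Repellers are symmetric. The support of an SRB measure also contains unstable curves, since its conditional densities are positive \cite{LY}.

Suppose that $f_t$ preserves area. The set of points which stay in $W$ for all positive times, or for all negative times, has the same area as $\Lambda_{t,\eps}$. If this area were positive, normalized area on $\Lambda_{t,\eps}$ would be an SRB measure. This proves Corollary \ref{noattr}.

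For a horseshoe of a H\'enon map, $d_s=h/|\lambda^-|$, where $h$ and $\lambda^\pm$ are the entropy and the exponents of some ergodic measure \cite{MM}. Ruelle's inequality gives $|\lambda^-|=\lambda^++\log(1/|b|)\ge h+\log2$. Also $h\le\log2$ by \cite{FM}. So $d_s\le1/2$. Since $d_u<1$ and area is contracted, Corollary \ref{henon} follows. \qed

\item \textbf{Concluding Remarks.}

For a given $\chi>0$, the countable Markov partitions of \cite{Sarig}, \cite{BO} code all ergodic measures of saddle type whose exponents lie outside $[-\chi,\chi]$. So for the parameters of Theorem \ref{main} a single such partition codes every ergodic measure on $\Lambda_{t,\eps}$.

The following heuristic count suggests that $2d_s+d_u<2$ is the limit for condition A1. A fold, followed by a branch of width $\omega$ and then by a second fold at distance $\omega$, recovers no expansion. This happens when the tip of the first fold falls into one of $\omega^{-d_u}$ intervals of length $\omega^2$. At that scale there are $\omega^{-2d_s}$ different tips. The excluded measure $\omega^{2-d_u-2d_s}$ is small exactly under our condition. Beyond it, such pairs of folds would have to be controlled instead of excluded.
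\ee

\end{document}
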